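\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\head}[1]{\par\bigskip\noindent{\bfseries #1}\ }
\newenvironment{stmt}[1]{\par\medskip\noindent{\bfseries #1.}\ \itshape}{\par\medskip}
\newcommand{\itm}[1]{\par\smallskip\noindent{\upshape #1}\ }
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}

\title{Finiteness of torsors on curves\\ over local and higher local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

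\begin{document}

\begin{abstract}
Let $C$ be a smooth curve over $k_0((s_1))\cdots((s_r))$, where $r\ge0$ and
$k_0$ is a local or algebraically closed field of characteristic $0$. We show
that the torsors under a smooth affine $C$-group have only finitely many
generic fibres. This proves, over these fields and for groups of every type,
the conjectured finiteness of forms with good reduction and the properness of
the global-to-local map.
\end{abstract}

\maketitle

\noindent{\bfseries Introduction.}
If $k$ is algebraically closed of characteristic $0$, a finite dimensional
simple Lie algebra has finitely many twisted forms over $k[t,t^{-1}]$, namely
its loop algebras. Pianzola [Pzl] proved this by treating the forms as torsors
and applying Steinberg's theorem to $k(t)$. Over other base fields Steinberg's
theorem is lost. Finiteness survives for the affine line [RgR] and the punctured
line [CGP] when $k$ satisfies Serre's condition (F), because on these two curves
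the torsors can be written down.

In their geometric form, the finiteness conjectures of Chernousov, A.~Rapinchuk
and I.~Rapinchuk predict that the particular curve is irrelevant. For any curve
$C$ over a field $k$ of type (F), a reductive $k(C)$-group should have finitely
many forms with good reduction at all points of $C$, and its global-to-local map
in Galois cohomology should have finite fibres (see [RR1] and [Rpk]). The case
of tori is understood ([RR1], [RR2]). For semisimple groups the known results
proceed type by type, through cohomological invariants. They reach for instance
spinor groups, certain unitary groups and $G_2$ ([CRR], [RR1], [Rpk]), and over
$p$-adic fields some further groups whose Rost invariant is under control
([HSz], [PPS]).

Here we prove both statements for all groups and all curves over $\mathbb R$,
over $p$-adic fields (with no condition on $p$), and over iterated Laurent series
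fields built on these or on an algebraically closed field. These are the
standard fields of type (F) in characteristic $0$, and their cohomological
dimension is unbounded. We do not reach arbitrary fields of type (F). The proof
uses no invariants and no case analysis. Over a local field, the generic fibre
of a torsor is unchanged by small deformations, while the anisotropic torsors
move in a family in which every sequence has a limit point. To pass from $\kappa$
to $\kappa((s))$, we extend all the torsors to one equivariant surface and compare
them on its closed fibre.

The main theorem is stated in {\bf 2}. Three facts about algebraic groups
({\bf 3} through {\bf 5}) come next, and in {\bf 6} we reduce to constant groups.
Equivariant torsors are introduced in {\bf 7}, extended in {\bf 8} and deformed
in {\bf 9}. Local fields are treated in {\bf 10}, and Laurent series fields in
{\bf 11} and {\bf 12}. The applications are in {\bf 13}.

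\head{0. Conventions and notation.}
All fields have characteristic $0$ and all schemes are $\Q$-schemes. Algebraic
groups are linear and may be disconnected; reductive groups are connected. The
identity component of $G$ is $G^\circ$, and its twist by a torsor $E$ is
${}^EG=\Aut(E)$. Cohomology is \'etale, and we use twisting freely ([Ser] I.5).
A \emph{curve} is smooth and irreducible, but need not be complete or
geometrically irreducible.

A \emph{local field} is $\mathbb R$, $\mathbb C$ or a finite extension of $\Q_p$.
By a \emph{higher local field of level $r\ge0$} we shall mean a field
\[
k=k_0((s_1))\cdots((s_r)),\qquad k_0\ \text{local or algebraically closed.}
\]
A finite extension of $k$ is again higher local of level $r$. Such a field is of
type (F), that is, it has finitely many extensions of each degree. Hence
$H^1(k,G)$ is finite for every algebraic $k$-group $G$ ([BS], [Ser] III.4).

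\head{1. Restricted sets of torsors.}
Let $C$ be a curve over a field $k$, let $F=k(C)$, and let $G$ be an algebraic
$F$-group. A \emph{model} of $G$ is a smooth affine group scheme $\cG$, over some
dense open $U\subset C$, with generic fibre $G$. Call a subset of $H^1(F,G)$
\emph{restricted} if it lies in the image of $H^1(U,\cG)$ for some model. Its
members are thus unramified outside one finite set of places. Two models agree
over a smaller open set, and any single homomorphism or torsor over $F$ spreads
out. Homomorphisms of groups and twisting bijections therefore carry restricted
sets to restricted sets.

\begin{stmt}{Theorem 2}
Let $C$ be a curve over a higher local field $k$ and let $F=k(C)$. For every
algebraic $F$-group $G$, every restricted subset of $H^1(F,G)$ is finite. In
particular, for every smooth affine $C$-group $\cG$ the map
$H^1(C,\cG)\to H^1(F,\cG)$ has finite image.
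\end{stmt}

The set $H^1(C,\cG)$ itself can be infinite, as the Picard group shows. The proof
of the theorem will be completed after {\bf 12}. Our first tool is the reduction
of structure theorem of Chernousov, Gille and Reichstein [CGR]. We include the
argument in the generality we need.

\begin{stmt}{Proposition 3}
Let $H$ be an algebraic $\Q$-group with $H^\circ$ reductive. There is a finite
$\Q$-subgroup $S\subset H$ such that $H^1(L,S)\to H^1(L,H)$ is onto for every
field $L$.
\end{stmt}

\begin{proof}
Let $T$ be a maximal torus and $N$ its normalizer in $H$. Every $H$-torsor over
$L$ reduces to $N$, since the twisted group has a maximal torus. There is a finite
$\Q$-subgroup $S_0$ with $N=TS_0$ ([BS] 5.11, [Brn]). Enlarging it, we may assume
that $S_0\cap T=T[a]$ for some $a\ge1$. Let $m$ be the product of the order of
$N/T$ and the degree of a splitting field of $T$, and put $S=S_0T[am]$.

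If $E$ is an $N$-torsor over $L$, the twisted torus ${}^ET$ is split by an \'etale
$L$-algebra of degree $m$, so $m$ kills $H^1(L,{}^ET)$. Now $E/S_0$ is a torsor
under ${}^E(T/T[a])\simeq{}^ET$, and $E/S$ is its image under multiplication by
$m$. Thus $E/S$ has an $L$-point.
\end{proof}

Next we construct a rational substitute for the exponential map. Raghunathan's
parametrization by products of tori plays a similar role in [GP], but we need a
map that commutes with conjugation.

\begin{stmt}{Proposition 4}
Let $H$ be as in Proposition 3, with Lie algebra $\fh$. There are an $H$-stable
Zariski open neighbourhood $\Omega$ of $0$ in $\fh$, and an $H$-equivariant
morphism $\phi:\Omega\to H$, with $\phi(0)=1$ and $d\phi_0=\mathrm{id}$.
\end{stmt}

\begin{proof}
Embed $H$ in $\GL(V)$ and put $(x,y)=\operatorname{tr}(xy)$. This form is
nondegenerate on $\fh$, and is positive definite on the cocharacter lattice of a
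maximal torus $T$ (we work over $\overline\Q$). Identify characters and
cocharacters with their differentials. There is an integer $q\ge1$ such that each
character $\chi$ of $T$ determines a cocharacter $\chi^*$ with
$(\chi^*,y)=q\chi(y)$ for $y\in\ft$. For regular $x\in\ft$ with $\det(1+x)\ne0$
set
\[
\psi(x)=\prod_\chi\chi^*\bigl(1+\chi(x)\bigr),
\]
where $\chi$ runs over the weights of $V$ with their multiplicities. The formula
commutes with the normalizer $N$ of $T$ and with the Galois action. The regular
semisimple locus of $\fh$ is $H\times^N\ft_{\rm reg}$, so $\psi$ extends to an
$H$-equivariant rational map from $\fh$ to $H$, defined over $\Q$.

For small $x\in\fh(\mathbb C)$ let $l(x)$ be the orthogonal projection to $\fh$ of
the matrix $\log(1+x)$. If $x$ lies in the Lie algebra $\ft$ of a maximal torus,
then so does $l(x)$, and $(l(x),y)=\sum_\chi\log(1+\chi(x))\chi(y)$ for $y\in\ft$.
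Hence $\psi(x)=\exp(q\,l(x))$ for small regular semisimple $x$. The right side is
holomorphic near $0$, and a rational function that is holomorphic near a point is
regular there. Thus $\psi$ is regular at $0$, with $\psi(0)=1$ and
$d\psi_0=q\cdot\mathrm{id}$. Take $\phi(x)=\psi(x/q)$ on its domain of definition.
\end{proof}

Part (ii) of the next result follows Harder's approach to weak approximation
[Hrd].

\begin{stmt}{Proposition 5}
{\upshape(i)} Let $G$ be an algebraic group over a higher local field $L$ and let
$m\ge1$. The $m$-th powers generate a subgroup of finite index in $G(L)$.
\itm{(ii)} Let $v_1,\dots,v_d$ be inequivalent discrete valuations of a field $K$
whose completions $K_i$ are higher local. Let $G$ be an algebraic $K$-group with
$G^\circ$ reductive. The closure of $G(K)$ in $\prod_iG(K_i)$ has finite index.
\end{stmt}

\begin{proof}
(i) We may assume $G$ connected. Unipotent elements are $m$-th powers, and $G(L)$
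maps onto the points of its reductive quotient, so we may assume $G$ reductive.
Let $T_0$ be a maximal split torus and $Z$ its centralizer. Then $G(L)$ is
generated by $Z(L)$ and unipotent elements ([SGA3] XXVI 5.2). The group
$L^\times/L^{\times m}$ is finite and $Z(L)/T_0(L)=(Z/T_0)(L)$. We may therefore
replace $G$ by $Z/T_0$, which is anisotropic.

We now use induction on the level. If $L$ is algebraically closed, $G$ is trivial.
If $L$ is local, $G(L)$ is compact and the subgroup in question is open. If
$L=\kappa((s))$, then $G(L)$ is bounded [Prs], so it stabilizes a lattice in a
faithful representation. The closure $\cG$ of $G$ in the linear group of this
lattice is a flat affine $\kappa[[s]]$-group with $\cG(\kappa[[s]])=G(L)$. It is
smooth because its fibres have characteristic $0$. By Hensel's lemma
$G(L)\to\cG(\kappa)$ is onto and its kernel consists of $m$-th powers. Apply the
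induction hypothesis to $\cG_\kappa$.

(ii) We may assume $G$ connected. The finite subgroups of $\GL_e(\Z)$ have bounded
order for each $e$, so there is an $m$ such that every maximal $K$-torus $T$ of $G$
is split by an extension $K'$ of degree dividing $m$. The source of the norm map
$R_{K'/K}(T_{K'})\to T$ is open in an affine space. Hence the closure of $T(K)$
contains all the $m$-th powers of $\prod_iT(K_i)$.

By (i) and symmetry, it suffices to show that $(g^m,1,\dots,1)$ lies in the
closure of $G(K)$ for each $g\in G(K_1)$. By density we may assume that $g$ lies
in a maximal $K_1$-torus $T_1$. The conjugation map
$G\times(\ft_1)_{\rm reg}\to\fg$ is smooth, and $\fg(K)$ is dense in $\fg(K_1)$.
So there are $h\in G(K_1)$, arbitrarily close to $1$, for which $hT_1h^{-1}$ is
defined over $K$. For these $h$ the element $(hg^mh^{-1},1,\dots,1)$ lies in the
closure. Let $h$ tend to $1$.
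\end{proof}

Call a $G$-torsor $E$ over a field \emph{anisotropic} if ${}^EG$ contains no copy
of $\Gm$.

\begin{stmt}{Proposition 6}
Let $k$ be of type {\upshape(F)} and let $F=k(C)$. Suppose that, for every
algebraic $\Q$-group $H$ with $H^\circ$ reductive, every restricted set of
anisotropic classes in $H^1(F,H)$ is finite. Then the conclusion of Theorem 2
holds for $F$.
\end{stmt}

\begin{proof}
We argue by induction on $\dim G$. Let $\cG$ be a model over $U$, which we shrink
when convenient.

First, $G/G^\circ$ extends to a finite \'etale quotient $\pi$ of $\cG$. The
fundamental group of $U$ is an extension of the Galois group of a field of type
(F) by a topologically finitely generated group. Hence $H^1(U,\pi)$ is finite.
After twisting, each fibre of $H^1(U,\cG)\to H^1(U,\pi)$ comes from torsors under
a twisted form of $\cG^\circ$. We may thus assume $G$ connected.

If $G'$ is the unipotent radical of $G$, or a split central torus, then
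$H^1(F,G)\to H^1(F,G/G')$ is injective. By induction we may assume that $G$ is
reductive with anisotropic centre.

If a torsor $E$ is not anisotropic, ${}^EG$ now has a proper parabolic subgroup.
There are finitely many types of parabolic subgroups. Fix one that occurs. After
twisting, we may assume that $\cG$ is reductive and has a parabolic subgroup
$\mathcal P$ of that type. If $E$ is a torsor over $U$ and $({}^E\cG)_F$ has a
parabolic subgroup of the same type, then the projective $U$-scheme
$E/\mathcal P$ has a rational section, hence a section (as in [Pzl] Proposition 3).
These torsors come from $H^1(U,\mathcal P)$, so by induction they have finitely
many generic fibres.

There remain the anisotropic classes. The group $G$ is a form of a split reductive
$\Q$-group $G_0$. It is given by a cocycle with values in
$G_0^{\rm ad}\rtimes\Theta$ for some finite subgroup $\Theta\subset\Out(G_0)$. By
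Proposition 3 it is the twist of $G_0$ by a torsor $\xi$ under a finite
$\Q$-subgroup $S$ of $G_0^{\rm ad}\rtimes\Theta$. Put $H=G_0\rtimes S$. Then $G$
is the identity component of ${}^\xi H$. The map
\[
H^1(F,G)\longrightarrow H^1(F,{}^\xi H)\simeq H^1(F,H)
\]
therefore has finite fibres, and it preserves restricted sets and anisotropy.
\end{proof}

\head{7. Equivariant torsors.}
From here through {\bf 12}, $H\subset\GL(V)$ is an algebraic $\Q$-group with
$H^\circ$ reductive, $S$ is as in Proposition 3, and $n$ is the order of $S$.
Recall that $\GL(V)/H$ is affine. As in the theory of parahoric bundles [BlS], we
shall trade ramification for the action of a finite group.

Let a finite group $\Gamma$ act on a scheme $Y$ that is quasi-projective over some
affine base. An \emph{equivariant torsor} is an $H$-torsor over $Y$ with a
compatible action of $\Gamma$ commuting with that of $H$. Isomorphisms and
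extensions of such torsors are always understood to be equivariant. Thus the
isomorphisms from $E$ to $E'$ are the invariant sections of the smooth affine
$Y$-scheme $\Isom(E,E')$. If $Y$ is integral and the action is faithful, an
equivariant torsor over the function field is the same thing as an $H$-torsor over
the field of invariants. We record three facts.

\itm{(a)} \emph{Isomorphisms lift modulo a stable ideal of a ring, if the ideal is
nilpotent or the ring is complete with respect to it.} Indeed, for an ideal of
square zero, the lifts of an invariant section form an affine space over a
$\Q$-vector space. Take the barycentre of a $\Gamma$-orbit.

\itm{(b)} Let $Y$ be connected and quasi-projective over a field $\kappa$, with a
$\kappa$-linear action. Suppose that a normal subgroup $I$ acts trivially and that
$\Gamma/I$ acts freely. At a geometric point, $I$ acts on the fibre of $E$ through
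a homomorphism $I\to H$, whose conjugacy class is the \emph{type} of $E$ at that
point. By the averaging in (a), the fixed point scheme $\Isom(E,E')^I$ is smooth
over $Y$, so its image is open. Comparing $E$ with constant torsors, we see that
the type is locally constant on $Y_{\bar\kappa}$.

The group $\Aut(E)^I$ descends to a smooth affine group $M$ over $Y/\Gamma$, whose
fibres have reductive identity components. \emph{If $E'$ has the same type as $E$
at one point, then $\Isom(E,E')^I$ descends to an $M$-torsor over $Y/\Gamma$.} One
recovers $E'$ by twisting $E$ by this torsor.

\itm{(c)} \emph{If $Y$ is finite and reduced over a field $\kappa$ of type
{\upshape(F)}, with a $\kappa$-linear action, it carries finitely many equivariant
torsors.} We may assume that $Y$ is a point. There are finitely many conjugacy
classes of homomorphisms from a finite group to $H(\bar\kappa)$ [Wei], hence
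finitely many types. By (b), the torsors of one type are classified by a subset of
the finite set $H^1(Y/\Gamma,M)$.

\medskip
The first half of the next result is standard (see [CTS] 6.13). The second half
will provide limits of sequences of torsors, in the spirit of Langton's theorem
[Lng]. Its gluing step is a known form of purity over valuation rings (see [GL]).

\begin{stmt}{Proposition 8}
Let $\Gamma$ act faithfully on an integral scheme $Y$.
\itm{(i)} Assume $Y$ is regular of dimension at most $2$, and let $E$ be an
equivariant torsor over a dense stable open $Y'$. If the generic fibre of $E$
extends to the semilocal ring of each orbit of codimension one points outside
$Y'$, then $E$ extends to $Y$. The condition holds at every orbit whose inertia
groups have order divisible by $n$.
\itm{(ii)} Assume $Y$ is a projective curve over $k$, with a $k$-linear action.
Let $O\supset k$ be a valuation ring with residue field $k$, divisible value group
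and fraction field $k'$. Every equivariant torsor over $Y_{k'}$ extends to $Y_O$.
\end{stmt}

\begin{proof}
(i) By spreading out and gluing, $E$ extends to the complement of finitely many
points of codimension two. Vector bundles extend across such points, and sections
of affine $Y$-schemes extend uniquely. This extends in turn the vector bundle
attached to $V$, its reduction to $H$, and the action of $\Gamma$.

For the last assertion, descend the generic fibre of $E$ to the field of
invariants and reduce it to an $S$-torsor. The ramification indices of this torsor
divide $n$. By Abhyankar's lemma its pullback is unramified at the given orbit, and
normalization gives an equivariant $S$-torsor over the semilocal ring.

(ii) Let $\Spec R_0$ be a nonempty affine open of $Y$, and put $R=R_0\otimes_kO$
and $R'=R_0\otimes_kk'$. Define a valuation on $R'$ by taking the least valuation
of the coordinates in a $k$-basis of $R_0$. Its valuation ring $\cV$ is the local
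ring of $Y_O$ at the generic point of the closed fibre. It has the same value group
as $O$, and
\[
R=R'\cap\cV. \tag{$*$}
\]
The valuation ring $\cV^\Gamma$ also has divisible value group and residue
characteristic $0$. The fraction field of its strict henselization is therefore
algebraically closed. So every $S$-torsor over its fraction field extends to
$\cV^\Gamma$, and by Proposition 3 the same holds for $H$-torsors. Hence the generic
fibre of the given equivariant torsor extends to $\cV$.

It remains to see that torsors over $R'$ and $\cV$ with the same generic fibre glue
uniquely to a torsor over $R$. Uniqueness then gives the compatibility on overlaps
and the action of $\Gamma$. By $(*)$, sections of an affine $R$-scheme over $R'$
and $\cV$ that agree generically come from a unique section over $R$. This proves
uniqueness, and reduces existence to the case $H=\GL(V)$.

Let then $M$ be a finite projective $R'$-module and $\Lambda$ a $\cV$-lattice in
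its generic fibre. Rescaling generators of the duals, we find a finitely generated
$R$-submodule $P\subset M^\vee\cap\Lambda^\vee$ that spans $M^\vee$ over $R'$ and
$\Lambda^\vee$ over $\cV$. A finitely generated $R$-module that is flat over $O$ is
finitely presented ([RyG] I 3.4.6). This applies to $P$. So $P^\vee$ localizes to
$M$ and to $\Lambda$, and it is the kernel of a map $R^a\to R^b$. The image of that
map is $O$-flat, hence finitely presented. It follows that $P^\vee$ is finitely
generated, hence finitely presented, and that its fibres over $\Spec O$ embed in
those of $R^a$. These fibres are torsion free on smooth curves, and so are flat. By
the fibrewise criterion of flatness, $P^\vee$ is projective.
\end{proof}

We now show that deformation does not change the generic fibre. For reductive
groups, with trivial $\Gamma$ and an isomorphism over the whole closed fibre, this
is due to Gille, Parimala and Suresh [GPS]; see also [BrS]. We need the equivariant
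statement and the reduced fibre. Our proof is a successive approximation of the
kind used in patching [HHK].

\begin{stmt}{Proposition 9}
{\upshape(i)} Let $(A,\fm)$ be a complete noetherian local ring. Let $Y$ be a
projective $A$-scheme with an $A$-linear action of $\Gamma$, whose reduced closed
fibre $Y_0$ has pure dimension one. Equivariant torsors $E$ and $E'$ that are
isomorphic over $Y_0$ are isomorphic over a stable open set containing the generic
points of $Y_0$.
\itm{(ii)} Let $Y$ be a projective curve over $k$ with a $k$-linear action of
$\Gamma$, and let $O\supset k$ be a henselian local ring with residue field $k$.
Let $E$ be an equivariant torsor over $Y_O$ with closed fibre $\bar E$. Then $E$ and
$\bar E\times_kO$ are isomorphic over a nonempty stable open subset of $Y_O$.
\end{stmt}

\begin{proof}
(i) Let $G=\Aut(E)$, with Lie algebra bundle $\fg$, and let $P$ be the $G$-torsor
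$\Isom(E,E')$. Twisting the map of Proposition 4 gives a $\Gamma$-equivariant map
$\phi$ from a neighbourhood of the zero section of $\fg$ to $G$.

Some ample line bundle on $Y/\Gamma$ has two sections without common zeros. They
define a finite invariant morphism $Y\to\mathbb P^1_A$. Let $W_0$ and $W_\infty$ be
the preimages of the standard affine neighbourhoods of $0$ and $\infty$, and let
$W=W_0\cap W_\infty$. Let $J$ be the ideal of $Y_0$, and choose $e\ge1$ with
$J^e\subset\fm\cO_Y$. The $A$-modules $H^1(Y,J^b\fg)$ are finite, and taking
invariants is exact. So for $0\le b<e$ there is a finite $A$-submodule
$\Lambda_b\subset(J^b\fg)(W)^\Gamma$ with
\[
(J^b\fg)(W)^\Gamma=\Lambda_b+(J^b\fg)(W_0)^\Gamma+(J^b\fg)(W_\infty)^\Gamma.
\tag{1}
\]
Put $\Lambda=\sum_b\Lambda_b$. For $j=ae+b$ with $0\le b<e$, put
$J_j=\fm^aJ^b+\fm^{a+1}\cO_Y$. Then
\[
J_1=J,\qquad JJ_j\subset J_{j+1},\qquad J_j=\fm^aJ^b+J_{j+1}. \tag{2}
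\]

We construct, for $j\ge1$, elements $c_j\in\Lambda\cap(J\fg)(W)$ and compatible
invariant sections $\sigma_0,\sigma_\infty$ of $P$ over $W_0,W_\infty$ modulo $J_j$,
such that $\sigma_\infty=\sigma_0\,\phi(c_j)$ on $W$ modulo $J_j$. For $j=1$ use the
given isomorphism and $c_1=0$. Given the data for $j$, lift the two sections modulo
$J_{j+1}$ by {\bf 7}(a). Write $1+\xi$ for the section of $G$ defined by a section
$\xi$ of $J_j\fg/J_{j+1}\fg$. Then $\sigma_\infty=\sigma_0\,\phi(c_j)(1+\xi)$ for
some invariant $\xi$ over $W$. By (1) and (2),
\[
\xi=\delta+\xi_0-\xi_\infty,
\]
where $\delta\in\fm^a\Lambda_b$ and $\xi_0,\xi_\infty$ are invariant sections of
$J_j\fg$ over $W_0,W_\infty$. Since $c_j\equiv0$ modulo $J$ and
$JJ_j\subset J_{j+1}$, the section $1+\xi_0$ commutes with $\phi(c_j)$, and
$\phi(c_j+\delta)=\phi(c_j)(1+\delta)$, both modulo $J_{j+1}$. So
$\sigma_0(1+\xi_0)$, $\sigma_\infty(1+\xi_\infty)$ and $c_{j+1}=c_j+\delta$ are the
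data for $j+1$.

The $c_j$ converge to an element $c$ of the finite module $\Lambda$, and
$c\equiv c_j$ modulo $J_j$. The invariant section $\phi(c)$ is defined on a stable
open $W'\subset W$ containing $W\cap Y_0$. The complement $Z$ of $W'$ in $Y$ is
proper with finite closed fibre, hence finite over $A$. As $A$ is complete,
$Z=Z_0\sqcup Z_\infty$, where the closed points of the two parts lie over $0$ and
$\infty$ respectively. Glue the trivial $G$-torsors over $Y\setminus Z_\infty$ and
$Y\setminus Z_0$ by means of $\phi(c)$. Our sections identify the result with $P$,
equivariantly and compatibly, modulo every power of $\fm$. By [EGA] 5.4.1 the two
torsors are equivariantly isomorphic over $Y$. Thus $P$ has an invariant section
over $W'$.

(ii) The torsor $E$ is defined over a finitely generated $k$-subalgebra of $O$. It
is therefore defined over the henselization $A$ of this subalgebra at the $k$-point
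induced by $O\to k$. Fix a nonempty stable affine open $\Spec R_0\subset Y$. By (i)
there are an $f\in R_0^\Gamma\otimes_k\hat A$, nonzero modulo the maximal ideal,
and an isomorphism between $E$ and $\bar E$ over $(R_0\otimes_k\hat A)[1/f]$. Pairs
consisting of an element $f$ and such an isomorphism form a functor that commutes
with filtered colimits. By Artin approximation ([Art] 1.12) there is such a pair
over $A$ with the same reduction modulo the maximal ideal. Push it forward along the
local homomorphism $A\to O$.
\end{proof}

\begin{stmt}{Proposition 10}
Theorem 2 holds when $k$ is a local field.
\end{stmt}

\begin{proof}
Suppose not. By Proposition 6 there are, after shrinking $C$, a group $H$ as in
{\bf 7} and $H$-torsors $E_1,E_2,\dots$ over $C$ whose generic fibres are
anisotropic and pairwise nonisomorphic. Choose $f\in F^\times$ with a simple zero at
each of the finitely many places of $F/k$ that are not on $C$. Let $Y$ be the
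projective curve with function field $F(\mu_n,f^{1/n})$, and let $\Gamma$ be the
Galois group of this field over $F$. By Proposition 8(i), the pullback of $E_i$
extends to an equivariant torsor $\tilde E_i$ over $Y$.

\smallskip
\emph{Step 1. The vector bundle $\tilde E_i\times^HV$ is semistable of degree $0$.}
For each representation $V'$ of $H$, consider the Harder--Narasimhan filtration of
$\tilde E_i\times^HV'$, indexed by slopes. It is $\Gamma$-stable and functorial in
$V'$. It is exact in $V'$ because representations of $H$ are semisimple. It is
compatible with tensor products because, in characteristic $0$, a tensor product of
semistable bundles is semistable ([HL] 3.1.4). All the slopes lie in the group
generated by those occurring for $V$, so we may rescale them to be integers.

Passing to generic fibres and descending, we obtain a tensor filtration of the fibre
functor $V'\mapsto(E_i)_F\times^HV'$. By a theorem of Saavedra, such a filtration
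over a field of characteristic $0$ is defined by a cocharacter of the automorphism
group of the fibre functor ([Svd] IV.2.4; see also [Zgl]). This group is
$({}^{E_i}H)_F$, which has no nontrivial cocharacter. Hence all the slopes are $0$.

\smallskip
\emph{Step 2. The $\tilde E_i$ lie in one family.} Semistable bundles on $Y$ of
fixed rank and degree are quotients of a single vector bundle ([HL] 1.7), so they
are given by $k$-points of one Quot scheme. Reductions to $H$, and actions of
$\Gamma$ on them, are given by sections of affine schemes of finite presentation
over the projective curve $Y$, subject to closed conditions. In families these too
are parametrized by schemes of finite type. We obtain a $k$-scheme $B$ of finite
type, an equivariant torsor $\mathcal E$ over $Y\times B$, and points $b_i\in B(k)$
with $\mathcal E_{b_i}\simeq\tilde E_i$. Replacing $B$ by the disjoint union of a
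finite affine cover, we may assume it affine.

\smallskip
\emph{Step 3. Passage to the limit.} Fix a nonprincipal ultrafilter on the set of
indices, and let $k'$ be the corresponding ultrapower of $k$. The classes of bounded
sequences form a valuation ring $O\subset k'$ containing $k$. Since $k$ is locally
compact, a bounded sequence has a limit along the ultrafilter, and this identifies
the residue field of $O$ with $k$. The ring $O$ is henselian, because a simple root
of a polynomial over $k$ moves continuously with the coefficients. Its value group is
divisible, because for each $m$ every element of $k^\times$ is an $m$-th power up to
a factor in a fixed compact subset of $k^\times$.

The sequence $(b_i)$ defines a point $b\in B(k')$. By Proposition 8(ii),
$\mathcal E_b$ extends to $Y_O$. Let $\bar E$ be the closed fibre of the extension.
By Proposition 9(ii), $\mathcal E_b$ and $\bar E_{k'}$ are isomorphic over a dense
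open subset of $Y_{k'}$. The open set and the isomorphism are described by finitely
many elements of $k'$. Together with the coordinates of $b$, these satisfy a finite
system of polynomial equations and inequations over $k$. Their $i$-th components
satisfy the same system for all $i$ in a set of the ultrafilter. For these infinitely
many $i$, the torsor $\tilde E_i$ is generically isomorphic to $\bar E$. The
corresponding $(E_i)_F$ are then isomorphic to one another, a contradiction.
\end{proof}

To go from $\kappa$ to $\kappa((s))$ we need finiteness on singular equivariant
curves over $\kappa$. The double cosets below are analogous to those of [HHK] and
[CHHKPS].

\begin{stmt}{Proposition 11}
Assume that Theorem 2 holds for all curves over the higher local field $\kappa$. Let
$Y_0$ be a reduced projective $\kappa$-scheme of pure dimension one with a
$\kappa$-linear action of $\Gamma$, not necessarily faithful. There is a finite
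stable set $\Sigma$ of closed points, containing the singular points and meeting
every irreducible component, such that the equivariant torsors over $Y_0$ fall into
finitely many isomorphism classes over the semilocal ring $R$ of $\Sigma$.
\end{stmt}

\begin{proof}
For an irreducible component $D$, let $\Gamma_D$ be its stabilizer and $I_D$ the
subgroup acting trivially on it. Let $D'\subset D$ be the dense open set where $Y_0$
is smooth and $\Gamma_D/I_D$ acts freely. Then $D'/\Gamma_D$ is a curve over
$\kappa$; call its function field $K_D$. Let $\Sigma$ be any finite stable set of
closed points that contains the singular points and meets every $D'$. Let $Q$ be the
total ring of fractions of $R$.

By {\bf 7}(c) the torsors fall into finitely many classes over $\Sigma$. Consider
those that are isomorphic over $\Sigma$ to a given $E_0$. By {\bf 7}(b), each of them
defines a torsor over $D'/\Gamma_D$ under a smooth affine group $M_D$ depending only
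on $E_0$. By Theorem 2 these $M_D$-torsors have finitely many generic fibres, so our
torsors fall into finitely many classes over $Q$. Changing $E_0$, it is enough to
treat the torsors $E$ that are isomorphic to $E_0$ both over $\Sigma$ and over $Q$.

Let $\hat R$ be the completion of $R$. The ring $\hat Q=\hat R\otimes_RQ$ is the
product of the completions of the fields $\kappa(D)$ at the places centred in
$\Sigma$. It contains $\hat R$ as an open subring, and $\hat R\cap Q=R$. Choose
isomorphisms $\alpha:E_0\to E$ over $\hat R$, using {\bf 7}(a), and
$\beta:E_0\to E$ over $Q$. With $G=\Aut(E_0)$, the element $\alpha^{-1}\beta$ defines
a class in
\[
G(\hat R)^\Gamma\,\backslash\,G(\hat Q)^\Gamma\,/\,G(Q)^\Gamma. \tag{3}
\]
This class determines $E$ over $R$. Indeed, if
$\alpha'^{-1}\beta'=g\,\alpha^{-1}\beta\,h$ for a second torsor $E'$, then
$\alpha'g\alpha^{-1}=\beta'h^{-1}\beta^{-1}$ is an isomorphism $E\to E'$ defined over
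$\hat R\cap Q$.

Finally, with $D$ running over representatives of the orbits of components,
\[
G(Q)^\Gamma=\prod_DM_D(K_D),\qquad
G(\hat Q)^\Gamma=\prod_D\prod_vM_D(K_{D,v}).
\]
Here $v$ runs over finitely many places of $K_D/\kappa$. Each $K_{D,v}$ is a Laurent
series field over a finite extension of $\kappa$, and so is higher local. By
Proposition 5(ii) the closure of $G(Q)^\Gamma$ has finite index. Since
$G(\hat R)^\Gamma$ is open, the set (3) is finite.
\end{proof}

\begin{stmt}{Proposition 12}
If Theorem 2 holds for all curves over the higher local field $\kappa$, then it holds
for all curves over $k=\kappa((s))$.
\end{stmt}

\begin{proof}
By Proposition 6 it suffices to show that $H^1(C,H)\to H^1(F,H)$ has finite image for
every curve $C$ over $k$. Put $A=\kappa[[s]]$.

\smallskip
\emph{Step 1. One surface for all torsors.} By [Lpm] and embedded resolution of
curves, $C$ is open in a regular integral projective $A$-scheme $X$ such that
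$X\setminus C$ is a strict normal crossings divisor. Cover $X$ by finitely many affine
opens $X_i$ on which the components of this divisor have equations $f_{ij}$. Let $F_i$
be the Galois extension of $F$ generated by $\mu_n$ and the $f_{ij}^{1/n}$. The
normalization $X_i'$ of $X_i$ in $F_i$ is regular, and its inertia groups over the
components of $X_i\setminus C$ have order $n$. Let $\tilde F$ be the compositum of the
$F_i$, and let $\Gamma=\Gal(\tilde F/F)$. Resolve the normalization of $X$ in
$\tilde F$ by Lipman's process of repeatedly blowing up the singular points and
normalizing. The result $Y$ is regular and projective over $A$, and $\Gamma$ acts on
it.

Let $E$ be an $H$-torsor over $C$. By Proposition 8(i) it extends equivariantly to
each $X_i'$, and so by pullback to each $Y\times_XX_i$. These extensions need not
agree. However, every orbit of codimension one points of $Y$ lies in some
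$Y\times_XX_i$. By Proposition 8(i) again, the pullback of $E$ to $Y\times_XC$ extends
to $Y$. It is therefore enough to show that the equivariant torsors over $Y$ have
finitely many generic fibres.

\smallskip
\emph{Step 2. Comparison on the closed fibre.} Let $Y_0$ be the reduced closed fibre
of $Y$ and $J$ its ideal. Take $\Sigma$ and $R$ as in Proposition 11. We shall show
that equivariant torsors $E$ and $E'$ over $Y$ that are isomorphic over $R$ are
generically isomorphic. This will finish the proof.

The given isomorphism extends to an isomorphism $\beta$ over $Y_0\setminus\Xi$, where
$\Xi$ is a finite stable set of smooth points of $Y_0$. Let
$\cO=\prod_{x\in\Xi}\hat\cO_{Y,x}$. The factor at $x$, with maximal ideal $\fm_x$, has
a unique coefficient field $\kappa_x$ containing $\kappa$. By averaging, the
surjections from $\fm_x$ onto the lines $\fm_x/(\fm_x^2+J)$ have $\kappa_x$-linear
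sections compatible with $\Gamma$. Let $y_x$ span the image of the section at $x$, and
put $y=(y_x)\in\cO$. Then $\Gamma$ multiplies $y$ by units, and
$\prod_x\kappa_x[[y_x]]$ is a stable subring of $\cO$ mapping isomorphically onto
$\cO/J\cO$. We thus have an equivariant ring section $\cO/J\cO\to\cO$.

By {\bf 7}(a), each of $E_\cO$ and $E'_\cO$ is isomorphic to the base change of its
reduction along this section, by an isomorphism that is the identity modulo $J$. Hence
the restriction of $\beta$ to $(\cO/J\cO)[1/y]$ lifts to an isomorphism
$\tilde\beta:E\to E'$ over $\cO[1/y]$.

The ring $\cO/(y,s)$ has finite length, so $\cO/y$ is finite over $A$. By Nakayama's
lemma it is a quotient of the semilocal ring of $Y$ at $\Xi$. Thus $Z=\Spec\cO/y$ is a
stable closed subscheme of $Y$ that meets $Y_0$ exactly in $\Xi$. As its local rings
are complete, the flat map $\Spec\cO\to Y$ is an isomorphism over $Z$. By formal gluing
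[MB] we may glue $E|_{Y\setminus Z}$ to $E'_\cO$ along $\tilde\beta$. The resulting
equivariant torsor $E''$ has the same generic fibre as $E$. Over $Y_0$, the map $\beta$
and the identity of $E'_{\cO/J\cO}$ glue to an isomorphism $E''\simeq E'$. By
Proposition 9(i), $E''$ and $E'$ are generically isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem 2]
If $k$ is algebraically closed, the first reduction in Proposition 6 lets us assume $G$
connected, and then $H^1(F,G)$ is trivial by Steinberg's theorem ([Ser] III.2.3). If $k$
is local, use Proposition 10. The general case follows from Proposition 12 by induction
on the level.
\end{proof}

For a closed point $x\in C$, let $F_x$ be the completion of $F$ at $x$ and $\cO_x$ its
valuation ring. A reductive $F$-group has \emph{good reduction} at $x$ if its base change
to $F_x$ extends to a reductive $\cO_x$-group. We can now prove the statements announced
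in the introduction.

\begin{stmt}{Corollary 13}
Let $C$ be a curve over a higher local field $k$ and let $F=k(C)$.
\itm{(i)} For every algebraic $F$-group $G$, the map
$H^1(F,G)\to\prod_{x\in C}H^1(F_x,G)$ has finite fibres.
\itm{(ii)} A reductive $F$-group has, up to isomorphism, finitely many $F$-forms with
good reduction at every closed point of $C$.
\itm{(iii)} Suppose $C=\Spec R$, and let $\mathcal A$ be any finite dimensional
$k$-algebra. As $\mathcal L$ runs over the twisted forms of the $R$-algebra
$\mathcal A\otimes_kR$, the $F$-algebras $\mathcal L\otimes_RF$ fall into finitely many
isomorphism classes.
\end{stmt}

\begin{proof}
(i) By twisting it suffices to treat the kernel. Fix a model $\cG$ over $U$. A torsor in
the kernel spreads out to a dense open subset of $U$. It extends across each of the
remaining points $x$ by gluing with the trivial torsor over $\cO_x$. So the kernel is
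restricted.

(ii) By the same gluing, a form with good reduction extends to a reductive $C$-group.
This is the twist of the split form $G_0$ by a torsor over $C$ under
$G_0^{\rm ad}\rtimes\Out(G_0)$. As $C$ is normal, the torsor reduces to
$G_0^{\rm ad}\rtimes\Theta$ for a finite subgroup $\Theta$, which matters only up to
conjugacy. The arithmetic group $\Out(G_0)$ has finitely many conjugacy classes of finite
subgroups ([PR] Theorem 4.3). Apply Theorem 2 to each of the resulting groups
$G_0^{\rm ad}\rtimes\Theta$.

(iii) The forms are classified by $H^1(C,\Aut(\mathcal A))$, as in [Pzl] \S7.
\end{proof}

\head{Example 14.}
Let $\mathcal A$ be a simple Lie algebra, say of type $E_8$. Two forms with isomorphic
generic fibres are Zariski locally isomorphic, by Nisnevich's theorem (see [Guo]) applied
to the identity component of the automorphism group. So over any affine curve, defined for
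instance over $\Q_2$ or $\mathbb C((s_1))\cdots((s_r))$, there are finitely many forms of
$\mathcal A$ up to Zariski local isomorphism. This is the shape that the finiteness in
[Pzl] Proposition 10 takes for general curves.

\head{Remark 15.}
Corollary 13(i) does not extend to varieties of dimension three, even over $\mathbb C$.
Totaro [Ttr] found complex abelian threefolds $X$ with $CH^2(X)/2$ infinite. By the
Bloch--Ogus sequence, $H^3(\mathbb C(X),\Z/2)$ then has infinitely many unramified classes.
Quadratic forms of dimension greater than $8$ over $\mathbb C(X)$ are isotropic, so each
class is a symbol, that is, the invariant of an octonion algebra. These algebras split over
the completion at every prime divisor, since the residue fields have cohomological dimension
$2$. Thus the global-to-local map for $G_2$ has infinite kernel.

We do not know what happens for surfaces, nor whether Theorem 2 holds over every field of
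type (F). The argument of {\bf 10} depends on local compactness, and a substitute for it
would be needed.

\end{document}
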